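\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\law}{\mathcal{L}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title{Asymptotic variance and the Koml\'os--Major--Tusn\'ady approximation for stationary Markov processes}
\author{Claude}
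\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that every square integrable functional of a stationary Markov process has finite asymptotic variance. We prove that the partial sums of a bounded functional can then be coupled with a Brownian motion with error $O(\log n)$, and those of a functional in $\LL^p$, $p>2$, with error $o(n^{1/p})$. These are the optimal rates of Koml\'os, Major and Tusn\'ady for independent variables. No irreducibility, reversibility or smoothness is assumed, and for reversible chains we prove a converse. The logarithmic rate holds more generally under the standard hypotheses of the spectral method. It therefore applies to geometrically ergodic chains, $m$-dependent sequences, uniformly hyperbolic maps and products of random matrices.
\end{abstract}

\section{Introduction}

Consider a stationary Markov chain $(\xi_n)_{n\in\mathbb Z}$ on a standard Borel space, with marginal law $\pi$ and transition operator $Qh(x)=\E(h(\xi_1)\mid\xi_0=x)$. We write $\LL^2_0(\pi)$ for the square integrable functions of mean zero. For such a function $g$, possibly with values in $\R^d$, put
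\[
X_i=g(\xi_i),\qquad S_n=S_n(g)=X_1+\dots+X_n .
\]

A recurring theme in the limit theory of $S_n$ is that much can be read off from its variance. For reversible ergodic chains, Kipnis and Varadhan \cite{KV} showed that $S_{[nt]}/\sqrt n$ converges weakly to a Brownian motion as soon as $\var(S_n)/n$ is bounded. For normal $Q$, Gordin and Lif\v{s}ic \cite{GL} obtained the central limit theorem under a condition on the spectral measure of $g$. Deligiannidis, Peligrad and Utev \cite{DPU} characterized linear and regularly varying growth of the variance in terms of the same measure. They recorded the problem of whether finite asymptotic variance is necessary for the central limit theorem in the reversible case, and Brown, Rosenthal and Zhou \cite{BRZ} have recently shown that it is for irreducible aperiodic chains.

These limit theorems are qualitative. We ask how close to a Brownian path the partial sums must be when the only information available is that asymptotic variances are finite:
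\begin{equation}\label{V}\tag{V}
\sup_{n\ge1}\frac{\var(S_n(f))}{n}<\infty\qquad\text{for every } f\in\LL^2_0(\pi).
\end{equation}
For reversible chains this is the variance bounding property of Roberts and Rosenthal \cite{RR}; see \cite{CL} for chain-wide central limit theorems in the normal case. Condition \eqref{V} is equivalent to the invertibility of $I-Q$ on $\LL^2_0(\pi)$. It involves neither irreducibility nor aperiodicity.

The benchmark is the independent case. Below, a Brownian motion $B$ is centered and may have any covariance matrix, and couplings are realized on an extension of the probability space. We say that $(S_n)$ \emph{admits the KMT approximation} if, for some covariance matrix and some $c,C>0$, there is for each $n$ a coupling with
\begin{equation}\label{KMT1}
\E\exp\Big(c\max_{k\le n}|S_k-B_k|\Big)\le Cn,
\end{equation}
and there is a coupling with
\begin{equation}\label{KMT2}
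S_n-B_n=O(\log n)\quad\text{almost surely.}
\end{equation}

\medskip\noindent\textbf{Theorem A} (Koml\'os, Major and Tusn\'ady \cite{KMT}, Major \cite{Maj}; Einmahl \cite{Ein} and Zaitsev \cite{Zai} for $d>1$). \emph{Let the $X_i$ be independent, identically distributed and centered. If $|X_1|$ has an exponential moment, then $(S_n)$ admits the KMT approximation. If $\E|X_1|^p<\infty$ with $p>2$, there is a coupling with $S_n-B_n=o(n^{1/p})$ almost surely.}

\medskip
For dependent variables, the general methods stop at an error of order $n^{1/4}$. This is the case for martingale approximation followed by Skorokhod embedding (see Wu \cite{Wu}). It is also the case for the spectral approach of Gou\"ezel \cite{Gou}, which gives $n^{1/4+\varepsilon}$ for bounded vector-valued functionals.

The better rates known to us exploit independent variables underlying the process. Merlev\`ede and Rio \cite{MR} used regeneration to reach $O(\log n)$ for bounded real functionals of geometrically ergodic chains with a one-step minorization. Berkes, Liu and Wu \cite{BLW} obtained $o(n^{1/p})$ for functions of an independent sequence which depend weakly on remote coordinates, and their method was adapted to random iterates in \cite{CDM}. For dynamical systems with an exponentially mixing tower, Korepanov \cite{Kor} proved the rate $o(n^\varepsilon)$, and Cuny, Dedecker, Korepanov and Merlev\`ede \cite{CDKM} the rate $O(\log^2n)$. A chain satisfying \eqref{V} need not regenerate, and a measurable $g$ need not have the regularity that these methods require.

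We prove that both rates of Theorem A hold under \eqref{V}, the first one for bounded functionals. The logarithmic rate is derived from a theorem which assumes only a spectral gap on some Banach space and analytic dependence of the tilted operators, as in the method of Nagaev and Guivarc'h \cite{HH}. We keep the dyadic scheme of \cite{KMT}. Without independence, that scheme needs the law of a midpoint given \emph{all} points revealed earlier, and there may be of order $n/\log n$ of them. The proof has four parts.
\begin{enumerate}
\item Gaussian noise of variance of order $\log n$ is added to the positions $S_k$, so that only small frequencies matter. Smoothing serves the same purpose in \cite{Gou}, where noise is added to block sums. Noise added to positions does not accumulate.
\item A saddle point argument, uniform in the number of variables, estimates the logarithmic gradient of the joint density of all the noisy increments.
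\item The standard synchronous coupling of two diffusions turns this estimate into a coupling of each midpoint with a Gaussian vector.
\item Gaussian isoperimetry yields \eqref{KMT1}. The rate $o(n^{1/p})$ follows by absorbing truncation errors into a drift, a device reminiscent of asymptotic coupling \cite{Hai}.
\end{enumerate}

\noindent\textit{Continuous-time processes.} The same conclusions hold for $\int_0^tg(\xi_s)\,\dd s$. In both settings we observe the process at independent random times, which removes periodicity. We return to the original clock by an argument of Merlev\`ede and Rio \cite{MR}.

Sections 2 and 3 state the results in discrete and continuous time, and Section 4 proves them. The Appendix lists the standard facts that we use and proves two coupling lemmas.

\section{Results for Markov chains}

\subsection{Relation between asymptotic variance and strong approximation}

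\begin{theorem}\label{th:main}
Let $(\xi_n)$ be a stationary Markov chain satisfying \eqref{V}, and let $g$ be a centered function with values in $\R^d$.
\begin{description}
\item[(a)] If $g$ is bounded, then $(S_n)$ admits the KMT approximation.
\item[(b)] If $\pi(|g|^p)<\infty$ with $p>2$, there is a coupling with $S_n-B_n=o(n^{1/p})$ almost surely.
\end{description}
In both cases $B$ has covariance $\Sigma=\lim_n\cov(S_n)/n$.
\end{theorem}

For reversible chains the hypothesis is exactly the right one.

\begin{theorem}\label{th:rev}
If $Q$ is self-adjoint, the following are equivalent:
\begin{description}
\item[(i)] condition \eqref{V} holds;
\item[(ii)] $(S_n(g))$ admits the KMT approximation for every bounded centered real $g$.
\end{description}
\end{theorem}

\begin{remark}
The rate in (a) cannot be improved for any bounded real $g$ with $\Sigma=\sigma^2>0$. Up to time $n$, the largest increment of $B$ over $\varepsilon\log n$ steps is almost surely asymptotic to $\sigma\sqrt{2\varepsilon}\log n$. That of $S$ is at most $\|g\|_\infty\varepsilon\log n$, which is smaller by a multiple of $\log n$ if $\varepsilon$ is small. The rate in (b) is optimal already for independent variables.

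In (a), boundedness cannot be relaxed to an exponential moment. If $Qh=(h+\pi(h))/2$ and $g$ has a centered exponential law, the chain spends $\varepsilon\log n$ consecutive steps at values above $\varepsilon\log n$ before time $n$. The error is then at least of order $\log^2n$.
\end{remark}

\subsection{Strong approximation under a spectral gap}

It is convenient to let the summands carry their own randomness. A stationary sequence $(\xi_k,X_k)$, with $X_k\in\R^d$ centered and $\F_k=\sigma(\xi_i,X_i:i\le k)$, is a \emph{Markov additive process} if the law of $(\xi_{k+1},X_{k+1})$ given $\F_k$ depends only on $\xi_k$. The case $X_k=g(\xi_k)$ is included. For $z\in\mathbb C^d$ let
\[
Q_zh(x)=\E\big(e^{z\cdot X_1}h(\xi_1)\mid\xi_0=x\big),
\]
where the dot product is bilinear. We also write $z^2=z\cdot z$.

\medskip\noindent\textbf{Condition (S).} There are a complex Banach space $(\B,\|\cdot\|)$ of $\pi$-integrable functions (or classes of functions) containing the constants, and a number $K\ge1$, such that $\|1\|\le K$ and
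\[
\pi(|h|)\le K\|h\|,\qquad \|Q^nh-\pi(h)\|\le Ke^{-n/K}\|h\|\qquad(h\in\B,\ n\ge0).
\]
Moreover, for $|z|<1/K$ the operators $Q_z$ act on $\B$, have norm at most $K$, and depend analytically on $z$.

\begin{theorem}\label{th:S}
Under Condition \textup{(S)}, both $(S_n)$ and the backward sums $X_0+X_{-1}+\dots+X_{-n+1}$ admit the KMT approximation, with covariance $\Sigma=\lim_n\cov(S_n)/n$.
\end{theorem}

No assumption is made at large frequencies, so lattice and singular distributions are allowed. For unbounded summands we have the following companion.

\begin{theorem}\label{th:p}
Let $(\xi_k,X_k)$ be a Markov additive process such that $Q$ has norm less than $1$ on $\LL^2_0(\pi)$ and $\E|X_1|^p<\infty$ for some $p>2$. Then there is a coupling with $S_n-B_n=o(n^{1/p})$ almost surely, where $B$ has covariance $\lim_n\cov(S_n)/n$.
\end{theorem}

\subsection{Examples}

Take the random walk on $SU(2)$ whose step is uniform on a finite symmetric set of matrices with algebraic entries generating a dense subgroup. It satisfies \eqref{V} by the theorem of Bourgain and Gamburd \cite{BG}. All its transition probabilities are singular with respect to $\pi$, so it has no regeneration structure. Theorem \ref{th:main} nevertheless gives the rate $O(\log n)$ for the occupation time of every Borel set.

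\begin{corollary}\label{cor}
After centering, each of the following admits the KMT approximation:
\begin{description}
\item[(a)] sums of a bounded $\R^d$-valued function along a stationary geometrically ergodic chain;
\item[(b)] partial sums of a bounded stationary $m$-dependent sequence in $\R^d$;
\item[(c)] Birkhoff sums of an $\R^d$-valued H\"older function over a topologically mixing subshift of finite type or Anosov diffeomorphism, under the Gibbs measure of a H\"older potential;
\item[(d)] $\log|A_n\cdots A_1v|$, where the $A_i$ are independent and identically distributed invertible matrices whose law is strongly irreducible and proximal, $\log\max(\|A_1\|,\|A_1^{-1}\|)$ has an exponential moment, and $v$ is an independent unit vector whose direction has the stationary law.
\end{description}
\end{corollary}

\section{Continuous-time Markov processes}

Let $(\xi_t)$ be a stationary, progressively measurable Markov process whose semigroup $(P_t)$ is strongly continuous on $\LL^2(\pi)$, with generator $L$. Put $S_t(g)=\int_0^tg(\xi_s)\,\dd s$.

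\begin{theorem}\label{th:cts}
Assume that $\sup_{t\ge1}\var(S_t(f))/t<\infty$ for every $f\in\LL^2_0(\pi)$, or equivalently that $L$ has a bounded inverse on $\LL^2_0(\pi)$. Then both conclusions of Theorem \ref{th:main} hold for $S_t(g)$, with time running over the real numbers.
\end{theorem}

The spectrum of $L$ may meet the imaginary axis away from the origin. The theorem covers every process satisfying a Poincar\'e inequality, in finite or infinite dimension.

\section{Proofs}

The letters $c,C$ denote positive constants which may change from line to line. We write $\|\cdot\|_p$ for $\LL^p$ norms, $\law(\cdot)$ for a law, and $\tv(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$. An \emph{auxiliary variable} is one that is independent of everything constructed before it.

\subsection{The joint density of the smoothed increments}

Assume (S). Analytic perturbation theory \cite{HH} provides analytic maps $\Lambda(z)\in\mathbb C$, $h_z\in\B$ and $\ell_z\in\B^*$ on a ball around $0$, with $\Lambda(0)=0$, $h_0=1$, $\ell_0=\pi$ and $\pi(h_z)=1$, such that
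\begin{equation}\label{pert}
\big\|Q_z^mh-e^{m\Lambda(z)}\ell_z(h)h_z\big\|\le Ce^{-cm}\|h\|.
\end{equation}
The radius and all bounds come from resolvent estimates for $Q$ and Cauchy estimates for $Q_z$, so they depend only on $K$ and $d$. In particular
\begin{equation}\label{mgf}
\E e^{z\cdot S_m}=\pi(Q_z^m1)=e^{m\Lambda(z)}\ell_z(1)+O(e^{-cm}).
\end{equation}
Hence $\Lambda$ is real for real $z$, $\nabla\Lambda(0)=0$, and $\cov(S_m)=m\Sigma+O(1)$ with $\Sigma=\nabla^2\Lambda(0)$.

In this subsection and the next we assume $\Sigma=I$, and \emph{all constants depend only on $K$ and $d$}. Fix $r>0$ so small that, for $|z|,|z'|\le3r\sqrt d$, the above holds, the derivatives of order at most three are bounded by $C$, and
\begin{equation}\label{small}
\|\nabla^2\Lambda(z)-I\|\le\tfrac1{10},\qquad|\ell_z(h_{z'})-1|\le\tfrac12 .
\end{equation}
Let $\Theta=[-r,r]^d$. From \eqref{mgf} and Markov's inequality,
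\begin{equation}\label{tail}
\PP(|S_m|\ge x)\le C\exp\big(-c\min(x^2/m,\,x)\big).
\end{equation}

Let $(Z_k)$ be auxiliary independent standard Gaussian vectors, let $a\ge1$, and put
\[
W_k=S_k+\sqrt a\,Z_k .
\]
Given integers $0=n_0<\dots<n_N$, write $m_j=n_j-n_{j-1}$, $Y_j=W_{n_j}-W_{n_{j-1}}$ and $Y=(Y_1,\dots,Y_N)$. For $R\ge1$ we study the density of $Y$ on $\mathcal G=\{y:\max_j|y_j|\le R\}$. We compare it with
\begin{equation}\label{model}
\tilde p(y)=\int_{\Theta^N}\prod_{j=1}^Ne^{m_j\Lambda(z_j)-z_j\cdot y_j}\prod_{j=0}^Ne^{a(z_j-z_{j+1})^2/2}\,\ell_{z_j}(h_{z_{j+1}})\,\frac{\dd t_1\cdots\dd t_N}{(2\pi)^{Nd}},
\end{equation}
where $z_j=\ii t_j$ and $z_0=z_{N+1}=0$.

\begin{lemma}\label{lem:dens}
Let $m_j\ge4a$ for all $j$, let $l\ge a$ be an integer, and let $p(y\mid x)$ be the density of $Y$ given $\xi_{-l}=x$. There are constants $C_1,c_1$ such that, if $\varepsilon:=C_1NR^{2d}e^{-c_1a}\le1$, then
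\[
\int_{\mathcal G}\|p(y\mid\cdot)-\tilde p(y)\|_1\,\dd y\le\varepsilon .
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be the density of $\sqrt aZ_0$. Let $u_k(s,y_{k+1},\dots,y_N,x)$ be the density of $(\sqrt aZ_{n_k},Y_{k+1},\dots,Y_N)$ given $\xi_{n_k}=x$. Then $u_N=\varphi(s)$, and the Markov property gives $u_{k-1}=\K_ku_k$, where
\[
\K_ku(s,y_k,x)=\varphi(s)\,\E\big(u(y_k+s-S_{m_k},\xi_{m_k})\mid\xi_0=x\big).
\]
Here and below the variables $y_{k+1},\dots,y_N$ are suppressed. If $\hat u(t)=\int e^{\ii t\cdot s}u(s,\cdot)\,\dd s$ is integrable in $t$, Fourier inversion gives
\[
\K_ku(s,y_k,\cdot)=\varphi(s)\int_{\R^d}e^{-\ii t\cdot(y_k+s)}Q_{\ii t}^{m_k}\hat u(t)\,\frac{\dd t}{(2\pi)^d}.
\]
For $\B$-valued $u$ define
\[
\tilde\K_ku(s,y_k,\cdot)=\varphi(s)\int_{\Theta}e^{-\ii t\cdot(y_k+s)}e^{m_k\Lambda(\ii t)}\ell_{\ii t}(\hat u(t))\,h_{\ii t}\,\frac{\dd t}{(2\pi)^d},
\]
so that
\begin{equation}\label{hatK}
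\widehat{\tilde\K_ku}(t')=\int_\Theta e^{-a|t'-t|^2/2}\,e^{m_k\Lambda(\ii t)-\ii t\cdot y_k}\,\ell_{\ii t}(\hat u(t))\,h_{\ii t}\,\frac{\dd t}{(2\pi)^d}.
\end{equation}
Put $v_N=u_N$ and $v_{k-1}=\tilde\K_kv_k$. Iterating \eqref{hatK} shows that $\tilde p=\pi(\hat v_0(0))$, while $p(y\mid\cdot)=Q^l\hat u_0(0)$.

We use a weak and a strong norm, in which each $y_j$ is integrated over $|y_j|\le R$:
\[
\|u\|_{\rm w}=\int|u|\,\dd s\,\dd y\,\dd\pi,\qquad
\|u\|_{\rm st}=\int\sup_{t\in\R^d}e^{a|t|^2/4}\|\hat u(t)\|\,\dd y .
\]
By stationarity $\K_k$ is a contraction for the weak norm, and $\|u_k\|_{\rm w}\le1$. We claim that, for some $C_0\ge K$,
\begin{align}
\|(\K_k-\tilde\K_k)u\|_{\rm w}&\le C_0R^de^{-ca}\|u\|_{\rm st},\label{LY1}\\
\|\tilde\K_ku\|_{\rm st}&\le C_0R^d\big(\|u\|_{\rm w}+e^{-ca}\|u\|_{\rm st}\big).\label{LY2}
\end{align}
For \eqref{LY1}, use \eqref{pert} when $t\in\Theta$. When $t\notin\Theta$, use that $Q_{\ii t}$ contracts $\LL^1(\pi)$ and that $\int_{|t|\ge r}e^{-a|t|^2/4}\dd t\le Ce^{-ca}$. The factor $R^d$ comes from the integration over $y_k$.

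For \eqref{LY2}, let $m'=\lfloor m_k/2\rfloor$. Applying $\pi$ in \eqref{pert} gives
\[
|e^{m'\Lambda(\ii t)}\ell_{\ii t}(h)|\le\|h\|_1+Ce^{-ca}\|h\|\qquad(t\in\Theta).
\]
By \eqref{small}, $|e^{(m_k-m')\Lambda(\ii t)}|\le e^{-m_k|t|^2/8}\le e^{-a|t|^2/2}$. Insert both bounds in \eqref{hatK} and use $|t'-t|^2+|t|^2\ge|t'|^2/2$. This proves the claim.

Suppose that $3C_0^2NR^{2d}e^{-ca}\le1$. Downward induction on $k$, using \eqref{LY1} and \eqref{LY2}, gives
\[
\|v_k\|_{\rm st}\le3C_0R^d,\qquad\|u_k-v_k\|_{\rm w}\le3C_0^2(N-k)R^{2d}e^{-ca},\qquad\|v_k\|_{\rm w}\le2 .
\]
The integral in the statement is at most $\|u_0-v_0\|_{\rm w}+Ce^{-cl}\|v_0\|_{\rm st}$, and the lemma follows.
\end{proof}

The next estimate is the main point. Its constants do not depend on $N$.

\begin{lemma}\label{lem:score}
There is $\epsilon_0>0$ with the following property. Suppose that $m\le m_j\le3m$ for all $j$, that $1\le a\le\epsilon_0m$, and that $\sqrt m\le R\le\epsilon_0m$. Then $\tilde p$ has no zero in $\mathcal G$, and for $y\in\mathcal G$ and every $j$,
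\[
\big|m_j\nabla_{y_j}\log|\tilde p(y)|+y_j\big|\le C\Big(1+\frac{|y_j|^2}{m}+\frac{aR}{m}\Big).
\]
\end{lemma}

\begin{proof}
We take $\epsilon_0$ as small as needed; note that $m\ge\epsilon_0^{-2}$. Fix $y\in\mathcal G$.

\emph{The saddle point.} With $\theta_0=\theta_{N+1}=0$, consider the equations
\begin{equation}\label{saddle}
m_j\nabla\Lambda(\theta_j)+a(2\theta_j-\theta_{j-1}-\theta_{j+1})=y_j,\qquad\theta_j\in\R^d,\quad1\le j\le N .
\end{equation}
Their solutions are the fixed points of the map whose $j$th component is
\[
\frac{y_j}{m_j}+\theta_j-\nabla\Lambda(\theta_j)-\frac a{m_j}(2\theta_j-\theta_{j-1}-\theta_{j+1}).
\]
On the ball $\max_j|\theta_j|\le2R/m$ this map has Lipschitz constant at most $\frac1{10}+4\epsilon_0\le\frac12$ for the maximum norm, and it sends the ball into itself. So \eqref{saddle} has a solution in the ball. It satisfies $\frac9{10}m_j|\theta_j|\le|y_j|+8aR/m$, and therefore
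\begin{equation}\label{theta}
|m_j\theta_j-y_j|\le Cm|\theta_j|^2+\frac{8aR}m\le C\Big(\frac{|y_j|^2}m+\frac{aR}m\Big).
\end{equation}

\emph{Change of contour.} Write $z_j=\theta_j+w_j$ in \eqref{model}. If $\vartheta$ is a coordinate of $\theta_j$, the corresponding coordinate of $w_j$ runs from $-\vartheta-\ii r$ to $-\vartheta+\ii r$. By Cauchy's theorem we may replace this segment by the broken line through $-\ii r$ and $\ii r$ with the same ends. Let $\Gamma_j$ be the product of the $d$ broken lines.

On $\Gamma_j$ we have $|\Re w|\le2\epsilon_0$, and $\Re w=0$ unless $|\Im w|\ge r$. Thus $|\Re w|\le|\Im w|/10$. By \eqref{small},
\[
\Lambda_j(w):=\Lambda(\theta_j+w)-\Lambda(\theta_j)-w\cdot\nabla\Lambda(\theta_j)
\]
has real part at most $-|w|^2/4$ on $\Gamma_j$. So does $\frac12w\cdot H_jw$, where $H_j=\nabla^2\Lambda(\theta_j)$ is a real matrix within $1/10$ of $I$. Consequently
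\[
\big|e^{m_j\Lambda_j(w)}-e^{m_jw\cdot H_jw/2}\big|\le Cm|w|^3e^{-m|w|^2/4}.
\]
The set $\Gamma_j\setminus\ii\Theta$ contributes $O(e^{-cm})$ to the integrals below. Comparison with the Gaussian integral over $\ii\Theta$ therefore gives
\[
\Big|\int_{\Gamma_j}e^{m_j\Lambda_j(w)}\dd w\Big|\ge cm^{-d/2},\qquad
\Big|\int_{\Gamma_j}w\,e^{m_j\Lambda_j(w)}\dd w\Big|\le Cm^{-d/2-1}.
\]
Let $\mu_j$ be the complex measure $e^{m_j\Lambda_j(w)}\dd w$ on $\Gamma_j$, divided by its total mass. With $\omega(w)=e^{m|w|^2/16}$ there is a constant $M\ge1$ such that
\begin{equation}\label{mu}
\Big|\int w\,\dd\mu_j\Big|\le\frac Mm,\qquad\int(1+\sqrt m|w|)\,\omega(w)^2\,\dd|\mu_j|\le M .
\end{equation}

By \eqref{saddle}, the terms linear in $w$ cancel in the exponent of \eqref{model}. Hence, for some nonzero number $D$,
\begin{equation}\label{chain}
\tilde p(y)=D\int\prod_{i=0}^Nk_i(w_i,w_{i+1})\prod_{i=1}^N\mu_i(\dd w_i),
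\end{equation}
where $w_0=w_{N+1}=0$ and
\[
k_i(w,w')=e^{a(w-w')^2/2}\,\frac{\ell_{\theta_i+w}(h_{\theta_{i+1}+w'})}{\ell_{\theta_i}(h_{\theta_{i+1}})}.
\]
Differentiating \eqref{model} before moving the contours shows that $-\nabla_{y_j}\tilde p(y)$ is given by \eqref{chain} with the extra factor $\theta_j+w_j$. On the contours,
\[
|k_i(w,w')-1|\le C\big(|w|+|w'|+a|w|^2+a|w'|^2\big)e^{a|w|^2+a|w'|^2}\le\delta\,\omega(w)\omega(w'),
\]
with $\delta=C(m^{-1/2}+a/m)$. We may assume that $\delta\le1/(24M^2)$.

\emph{Integrating out the other variables.} Define
\[
\alpha_1(w)=k_0(0,w),\qquad\alpha_{i+1}(w')=\frac{\int\alpha_i(w)k_i(w,w')\,\mu_i(\dd w)}{\int\alpha_i\,\dd\mu_i}.
\]
We claim that $|\alpha_i-1|\le4M\delta\omega$. This holds for $i=1$. If it holds for $i$, then $|\alpha_i|\le2\omega$ and $|\int\alpha_i\,\dd\mu_i|\ge1/2$, so
\[
|\alpha_{i+1}(w')-1|\le2\int|\alpha_i(w)|\,|k_i(w,w')-1|\,|\mu_i|(\dd w)\le4M\delta\,\omega(w').
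\]
Thus integrating $w_1,\dots,w_{j-1}$ out of \eqref{chain} leaves a nonzero multiple of $\alpha_j(w_j)$. In the same way, integrating out $w_N,\dots,w_{j+1}$ leaves a nonzero multiple of a function $\beta_j(w_j)$ with $|\beta_j-1|\le4M\delta\omega$.

Since $|\alpha_j\beta_j-1|\le12M\delta\omega^2$, we have $|\int\alpha_j\beta_j\,\dd\mu_j|\ge1/2$, so $\tilde p(y)\ne0$. Moreover, by \eqref{mu},
\[
\Big|\frac{\nabla_{y_j}\tilde p(y)}{\tilde p(y)}+\theta_j\Big|
=\frac{|\int w\,\alpha_j\beta_j\,\dd\mu_j|}{|\int\alpha_j\beta_j\,\dd\mu_j|}
\le\frac Cm+\frac{C\delta}{\sqrt m}\le\frac Cm\Big(1+\frac a{\sqrt m}\Big).
\]
Take real parts, multiply by $m_j$, and use \eqref{theta} and $R\ge\sqrt m$.
\end{proof}

\subsection{The dyadic coupling}

\begin{proposition}\label{prop}
Assume \textup{(S)} and $\Sigma=I$. There is $C=C(K,d)$ such that, for all $n\ge1$ and $q\ge\max(\log n,C)$, one can construct a standard Brownian motion $(B_t)_{t\le n}$, as a function of $X_1,\dots,X_n$ and an auxiliary variable, with
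\begin{equation}\label{propeq}
\PP\Big(\max_{k\le n}|S_k-B_k|>Cq\Big)\le e^{-q},\qquad\E\,\tv\big(\law(B\mid\F_0),\law(B)\big)\le e^{-q}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: parameters.} Put
\[
\varrho=A_0\sqrt q,\qquad a=A_1q,\qquad l=\lceil A_2q\rceil,
\]
where the large constants $A_0,A_1,A_2$ are chosen in this order. In particular $\varrho^2/l$ and $a/l$ are as small as we wish.

By \eqref{tail}, outside an event of probability $e^{-3q}$ all increments of $S$ over at most $5l$ steps within $[0,n]$ are bounded by $Cq$. The same is true for any standard Brownian motion. If $n<3l$ we may therefore take $B$ independent of the process. Otherwise we take it independent on $[0,l]$ and construct its increments on $[l,n]$. After shifting time and renaming $n$, it is enough to prove \eqref{propeq} for $n\ge2l$, with $\F_{-l}$ in place of $\F_0$ and $e^{-2q}$ in place of $e^{-q}$.

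\emph{Step 2: coordinates.} Choose $J\ge0$ with $2l\le n2^{-J}<4l$. For $0\le k\le J$, the points $\lfloor in2^{-k}\rfloor$ divide $[0,n]$ into the intervals of generation $k$. Those of generation $J$ form the \emph{grid}. For each interval $I$, let $\eta_I$ be the increment of $W$ over $I$ divided by $\sqrt{|I|}$. If $I$ has children $I'$ and $I''$, then
\begin{equation}\label{rot}
\eta_I=\sqrt{\tfrac{|I'|}{|I|}}\,\eta_{I'}+\sqrt{\tfrac{|I''|}{|I|}}\,\eta_{I''},\qquad\text{and we set}\qquad
\zeta_I=\sqrt{\tfrac{|I''|}{|I|}}\,\eta_{I'}-\sqrt{\tfrac{|I'|}{|I|}}\,\eta_{I''}.
\end{equation}
This change of variables is orthogonal. For $I$ of generation $k<J$ put $m_I=\lfloor n2^{-k-1}\rfloor$. We add an index $*$, with $\zeta_*=\eta_{[0,n]}$, $\eta_*=0$ and $m_*=n$.

Reveal $\zeta_*$ first, and then the $\zeta_I$ one at a time, generation by generation. At each stage the revealed data are equivalent to the increments of $W$ over a partition of $[0,n]$. Just after $\zeta_I$ is revealed, all lengths in this partition lie in $[m_I,3m_I]$.

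Let $\Omega_0$ be the event that $|\eta_I|\le\varrho/2$ for all intervals $I$. On it, $|\zeta_I|\le\varrho$ for all $I$. Since $a,\varrho^2\le l$, \eqref{tail} gives $\PP(\Omega_0^c)\le Cne^{-c\varrho^2}$. Choose $A_0$ so that
\[
\PP(\Omega_0^c)\le e^{-5q},\qquad\PP(|Z_0|>\varrho/2)\le e^{-5q}.
\]
To the partition obtained after revealing $\zeta_I$ we apply Lemmas \ref{lem:dens} and \ref{lem:score}, with $m=m_I$ and $R=4\varrho\sqrt m$. Since $N,m\le e^q$, we can choose $A_1$ so that $\varepsilon\le e^{-5q}$ in Lemma \ref{lem:dens}. The remaining hypotheses hold when $A_2$ is large.

\emph{Step 3: a kernel for each $\zeta_I$.} Call the data $\mathbf y$ revealed before $\zeta_I$ \emph{good} if all normalized increments $\eta$ over the corresponding partition have norm at most $\varrho$. The empty data are good. For good $\mathbf y$ and $|\zeta|\le2\varrho$, the increments determined by $(\mathbf y,\zeta_I=\zeta)$ lie in $\mathcal G$. Evaluate $\tilde p$ there and set $V(\zeta)=\log|\tilde p|+|\zeta|^2/2$. Lemma \ref{lem:score} and the orthogonality of \eqref{rot} give
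\[
|\nabla V(\zeta)|\le H(\zeta):=\frac{C_2}{\sqrt m}\Big(1+|\eta_I|^2+\min(|\zeta|,2\varrho)^2+\frac{a\varrho}{\sqrt m}\Big),
\]
where $C_2$ does not depend on $A_0,A_1,A_2$. If $A_2$ is large, then $H$ is $\frac12$-Lipschitz on $\R^d$ and $H\le\frac\varrho4\sqrt{l/m}$.

Fix a smooth $1$-Lipschitz map $\chi$ from $\R^d$ into the ball of radius $2\varrho$, with bounded second derivatives, which is the identity on $\mathbb B=\{|\zeta|\le\varrho\}$. Then $|\nabla(V\circ\chi)|\le H$ everywhere. Let $\mu_{\mathbf y}$ be the probability law with density proportional to $\exp(-|\zeta|^2/2+V(\chi(\zeta)))$. For data which are not good, let $\mu_{\mathbf y}$ be standard Gaussian.

Generate a family $(\zeta_I^\circ)$ successively from these kernels. At each step use the coupling of Lemma \ref{lem:ou} with a stationary Ornstein--Uhlenbeck path $(G_I(t))_{t\le0}$. This coupling depends measurably on the data. The conditional law of the path does not depend on the past, so the paths are independent. Put
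\[
G_I=G_I(0),\qquad\Xi_I=|G_I|^2+\int_0^\infty e^{-t/2}|G_I(-t)|^2\,\dd t .
\]
By Jensen's inequality, $\E e^{\Xi_I/12}\le C$. Whenever the data are good,
\begin{equation}\label{node}
|\zeta_I^\circ-G_I|\le\frac C{\sqrt{m_I}}\Big(1+|\eta_I^\circ|^2+\Xi_I+\frac{a\varrho}{\sqrt{m_I}}\Big),\qquad
|\zeta_I^\circ-G_I|\le\frac\varrho2\sqrt{\frac l{m_I}},
\end{equation}
where $\eta^\circ$ is computed from $\zeta^\circ$. The second bound shows that $\mu_{\mathbf y}(\mathbb B^c)\le e^{-5q}$.

\emph{Step 4: comparison with the true law.} Let $\nu_{\mathbf y}$ be the true conditional law of $\zeta_I$ given the earlier data. For good $\mathbf y$,
\[
\tv(\nu_{\mathbf y},\mu_{\mathbf y})\le\nu_{\mathbf y}(\mathbb B^c)+\mu_{\mathbf y}(\mathbb B^c)+\nu_{\mathbf y}(\mathbb B)\,\tv\big(\nu_{\mathbf y}(\cdot\mid\mathbb B),\mu_{\mathbf y}(\cdot\mid\mathbb B)\big).
\]
On $\mathbb B$, the two laws have densities proportional to the unconditional density $p$ of the increments and to $|\tilde p|$. For nonnegative functions $f_1,f_2$, the distance between their normalizations is at most $\int|f_1-f_2|\big/\int f_1$. So the last term, averaged over good data under the true law, is at most $\int_{\mathcal G}|p-\tilde p|\le e^{-5q}$.

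Data which are not good, and values of $\zeta_I$ outside $\mathbb B$, occur only on $\Omega_0^c$. Hence the expected distance at each step is at most $4e^{-5q}$. There are at most $e^q$ steps, so by \eqref{chainrule} the laws of $(\zeta_I)$ and $(\zeta_I^\circ)$ are within $4e^{-4q}$.

Using an auxiliary variable, we can therefore construct $(\zeta_I^\circ,G_I,\Xi_I)_I$ from $(\zeta_I)_I$ so that $\zeta^\circ=\zeta$ outside an event of probability $4e^{-4q}$. Let $B$ be the standard Brownian motion whose coordinates $\zeta_I$ in the sense of Step 2 are the $G_I$, completed between grid points by independent bridges.

\emph{Step 5: the error.} Work on $\Omega_0\cap\{\zeta^\circ=\zeta\}$, where \eqref{node} holds for all $I$. A \emph{branch} consists of $*$ and the strict ancestors of one interval of generation $J$. On the grid, $W_k-W_0=\sum_I\Delta_I(k)\zeta_I$ and $B_k=\sum_I\Delta_I(k)G_I$. Here $\Delta_*(k)=k/\sqrt n$, and $\Delta_I$ is a tent function supported on $I$, of height at most $\sqrt{|I|}/2$. Thus for each grid point $k$ there is a branch along which
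\begin{equation}\label{branch}
|W_k-W_0-B_k|\le C\sum_I\Big(1+|\eta_I|^2+\Xi_I+\frac{a\varrho}{\sqrt{m_I}}\Big).
\end{equation}
A branch has $J+1\le Cq$ elements, and along it the $m_I$ decrease geometrically and exceed $l$. So the first and last terms contribute at most $Cq$.

By \eqref{rot}, $|\eta_{I'}|\le\frac34|\eta_I|+|\zeta_I|$ for either child $I'$ of $I$. Young's inequality and the second bound in \eqref{node} then give
\[
\sum_I|\eta_I|^2\le C\sum_I|\zeta_I|^2\le C\sum_I\Xi_I+C\varrho^2 .
\]
Along a given branch the $\Xi_I$ are independent, so $\sum_I\Xi_I\le Cq$ outside an event of probability $e^{-5q}$. There are at most $e^q$ branches. Also $\sqrt a\max_{k\le n}|Z_k|\le Cq$ outside an event of probability $e^{-4q}$. Together with \eqref{branch} and the bounds on short increments from Step 1, this proves the first estimate in \eqref{propeq}.

Finally, $B$ is a function of the vector $Y$ of grid increments and of an auxiliary variable. By Lemma \ref{lem:dens} and the Markov property,
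\[
\E\,\tv\big(\law(Y\mid\F_{-l}),\law(Y)\big)=\frac12\int\|p(y\mid\cdot)-p(y)\|_1\,\dd y\le e^{-5q}+\PP(\Omega_0^c).
\]
This proves the second estimate.
\end{proof}

\subsection{Proofs of the results stated in Sections 2 and 3}

\begin{proof}[Proof of Theorem \ref{th:S}]
Suppose first that $\Sigma v=0$ for a unit vector $v$. Then $\var(v\cdot S_n)$ is bounded, so $|\E e^{\ii tv\cdot S_n}-1|\le Ct^2$. By \eqref{mgf}, for small real $t$ we get $|e^{n\Lambda(\ii tv)}-1|\le1/2$ for all large $n$, which forces $\Lambda(\ii tv)=0$. By analyticity $\Lambda(zv)\equiv0$, and hence $\sup_n\E e^{c|v\cdot S_n|}<\infty$. So \eqref{KMT1} and \eqref{KMT2} hold for $v\cdot S_n$ with $B=0$. Since (S) is preserved by linear maps of $X$, we may assume that $\Sigma=I$.

Proposition \ref{prop}, with $q=\log n+x+C$, provides for all $n\ge2$ and $x\ge0$ a coupling with
\begin{equation}\label{prok}
\PP\Big(\max_{k\le n}|S_k-B_k|>C(\log n+x)\Big)\le e^{-x}.
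\end{equation}
Lemma \ref{lem:iso} turns this into \eqref{KMT1}.

For \eqref{KMT2}, let $t_j=2^{2^j}$. For large $j$ apply Proposition \ref{prop} on $[t_{j-1},t_j]$, with $q_j=\log t_j$ and independent auxiliary variables. This gives Brownian pieces $B^{(j)}$. By the Borel--Cantelli lemma, the error on the $j$th interval is eventually at most $Cq_j$.

By \eqref{propeq} and \eqref{chainrule}, the law of $(B^{(j)})_{i\le j\le i'}$ is within $\sum_{j\ge i}e^{-q_j}$ of the product of its marginals, for every $i'$. Goldstein's theorem (Appendix \ref{app:std}) provides independent pieces which agree with $B^{(j)}$ for all large $j$. Their concatenation is a Brownian motion $B$, and for $t_{j-1}<n\le t_j$,
\[
|S_n-B_n|\le C\sum_{i\le j}q_i+O(1)\le4C\log n+O(1).
\]

Reversing a path on a finite interval at most doubles the error, which gives \eqref{KMT1} for the backward sums. For \eqref{KMT2} use the intervals $[-t_j,-t_{j-1}]$, applying \eqref{chainrule} to any finite number of pieces in chronological order.
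\end{proof}

\begin{proof}[Proof of Theorem \ref{th:p}]
Let $\kappa<1$ be the norm of $Q$ on $\LL^2_0(\pi)$ and let $f(x)=\E(X_1\mid\xi_0=x)$. By interpolation, $u=\sum_{k\ge0}Q^kf$ converges in $\LL^p$. The variables $D_k=X_k+u(\xi_k)-u(\xi_{k-1})$ are martingale differences, the asymptotic covariance is $\Sigma=\cov(D_1)$, and $X_1\mapsto D_1$ is a bounded linear map in $\LL^2$. On the kernel of $\Sigma$, the sum $S_n$ equals $u(\xi_0)-u(\xi_n)$, which is $o(n^{1/p})$ almost surely. So we may assume that $\Sigma=I$.

\emph{Step 1: dependence on the bound.} Suppose for the moment that $|X_1|\le M$ for an integer $M\ge1$. We show that Proposition \ref{prop} holds with error $CMq$, where $C$ depends only on $\kappa$, $d$ and an upper bound for $\|X_1\|_2$.

Let $|z|\le c/M$, with $c$ small, and let $h=\alpha+h_0$ with $\pi(h_0)=0$. We have
\[
|e^{z\cdot X_1}-1|\le2c,\qquad\|e^{z\cdot X_1}-1\|_2\le C|z|,\qquad|\E e^{z\cdot X_1}-1|\le C|z|^2 .
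\]
Hence
\begin{align*}
|\pi(Q_zh)|&\le(1+C|z|^2)|\alpha|+C|z|\,\|h_0\|_2,\\
\|Q_zh-\pi(Q_zh)\|_2&\le C|z||\alpha|+(\kappa+2c)\|h_0\|_2 .
\end{align*}
Square and add these inequalities, and absorb the cross terms using $\kappa+2c<1$. This shows that $Q_z$ has norm at most $1+C|z|^2$ on $\LL^2(\pi)$.

The process $\big(\xi_{kM^2},(S_{kM^2}-S_{(k-1)M^2})/M\big)$ has tilted operators $(Q_{z/M})^{M^2}$ and asymptotic covariance $I$. It therefore satisfies (S) on $\LL^2(\pi)$, with $K$ independent of $M$. Apply Proposition \ref{prop} to its complete blocks in $[0,n]$, rescale, and extend $B$ independently up to time $n$. For $k\le M^2$ we have $\E e^{c|S_k|/M}\le C$, and likewise for $B$. So the intermediate times also cost at most $CMq$, outside an event of probability $e^{-2q}$. Replacing $q$ by $2q$ gives the claim.

\emph{Step 2: approximation within cells.} Fix an integer $\gamma$ with $\gamma(\frac12-\frac1p)>\frac32$. The $j$th cell is $(t_{j-1},t_j]$, where now $t_j=j^\gamma$. Its length is $L_j\asymp t_j/j$. For large $j$ put
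\[
b_j=t_j^{1/p},\qquad M_j=\lceil b_j/\log^2j\rceil,\qquad\delta_j=\|X_11_{|X_1|>M_j}\|_2\le CM_j^{1-p/2}.
\]
Then $\delta_j\sqrt{L_j}\le Cb_jj^{-1/3}$. On the $j$th cell split each $X_k$ into three centered parts, according as $|X_k|$ lies in $(b_j,\infty)$, $(M_j,b_j]$ or $[0,M_j]$.

Almost surely $|X_k|\le k^{1/p}$ for large $k$. So the first part eventually reduces to its centering, whose total over the cell is at most $CL_jb_j^{1-p}=o(b_j)$.

Let $U_j$ be the largest norm of a partial sum of the second part within the cell. For $s>\max(p,3)$, inequality \eqref{ros} gives
\[
\sum_j\E\Big(\frac{U_j}{b_j}\Big)^s\le C\sum_jj^{-s/3}+C\,\E\Big(|X_1|^s\sum_{j:\,t_j\ge|X_1|^p}L_jt_j^{-s/p}\Big)\le C+C\,\E|X_1|^p .
\]
Thus $U_j=o(b_j)$ almost surely.

The third part is bounded by $2M_j$, and its asymptotic covariance $\Sigma_j$ is within $C\delta_j$ of $I$. Multiply it by $\Sigma_j^{-1/2}$ and apply Step 1 with $q=\gamma\log j$. We obtain a standard Brownian piece $B^{(j)}$ such that $\Sigma_j^{1/2}B^{(j)}$ is eventually within $CM_j\log j=o(b_j)$ of the partial sums of this part. Replacing $\Sigma_j^{1/2}$ by $I$ eventually costs at most $C\delta_j\sqrt{L_j\log j}=o(b_j)$. Altogether,
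\begin{equation}\label{cell}
\max_{k\le L_j}\big|S_{t_{j-1}+k}-S_{t_{j-1}}-B^{(j)}_k\big|=o(b_j)\quad\text{almost surely.}
\end{equation}

\emph{Step 3: preventing accumulation.} Let $e_j=S_{t_j}-S_{t_{j-1}}-B^{(j)}_{L_j}$ if this has norm at most $b_j$, and $e_j=0$ otherwise. Correct each error during the next cell by setting
\[
\hat B^{(j)}_t=B^{(j)}_t+\frac t{L_j}\,e_{j-1},\qquad0\le t\le L_j .
\]
The errors now telescope. By \eqref{cell}, the concatenation of the $\hat B^{(j)}$ differs from $S_n$ by $o(n^{1/p})$.

The vector $e_{j-1}$ is determined by $\F_{t_{j-1}}$ and the earlier auxiliary variables. Adding the drift $te/L$ moves Wiener measure on $[0,L]$ by at most $|e|/\sqrt L$ in total variation. By \eqref{propeq}, the law of $\hat B^{(j)}$ given the earlier pieces is therefore at expected distance at most $j^{-\gamma}+b_j/\sqrt{L_j}$ from Wiener measure. This is summable by the choice of $\gamma$. By \eqref{chainrule} and Goldstein's theorem, there are independent Brownian pieces which agree with $\hat B^{(j)}$ for all large $j$. Their concatenation is the required $B$.
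\end{proof}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:cts}]
In discrete time write $L=Q-I$. Let $M_tf=t^{-1}\E(S_t(f)\mid\xi_0=\cdot)$. The variance hypothesis and the uniform boundedness principle show that $M_t$ has norm $O(t^{-1/2})$ on $\LL^2_0(\pi)$. Since $\|h-M_th\|_2\le t\|Lh\|_2$, a large $t$ gives $\|h\|_2\le C\|Lh\|_2$ for all centered $h$ in the domain of $L$.

Let $T_k=\tau_1+\dots+\tau_k$, where the auxiliary variables $\tau_i$ are independent. They are uniform on $\{0,1\}$ in discrete time and standard exponential in continuous time. Write $\bar\tau=\E\tau_1$. The chain $(\xi_{T_k})$ has transition operator $(I+Q)/2$, respectively $(I-L)^{-1}$. Its norm on $\LL^2_0(\pi)$ is less than $1$, because
\[
\big\|\tfrac12(I+Q)h\big\|_2^2\le\|h\|_2^2-\tfrac14\|Lh\|_2^2,\qquad\text{respectively}\qquad\|(I-L)h\|_2^2\ge\|h\|_2^2+\|Lh\|_2^2 .
\]
In particular $L$ is onto $\LL^2_0(\pi)$, and so invertible. Conversely, if $L$ is invertible, then $S_t(f)$ is a martingale with stationary increments plus a term bounded in $\LL^2$. This proves the equivalence of the two hypotheses and the existence of $\Sigma$.

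Consider the Markov additive process with states $\xi_{T_k}$ and partial sums $(S_{T_k},T_k-k\bar\tau)$. If $g\in\LL^p$, it satisfies the hypotheses of Theorem \ref{th:p}. If $g$ is bounded, its first summand is bounded by $C(1+\tau_1)$. As $\tau_1$ is independent of $\xi$, the power series of the tilted operator then converges in operator norm on $\LL^2(\pi)$ for small $z$, so (S) holds. The two components are uncorrelated, because $\E(S_{T_k}\mid T_k)=0$.

Write $\approx$ for equality up to an error which is almost surely logarithmic in case (a), and of smaller order than the $1/p$th power of time in case (b). Theorems \ref{th:S} and \ref{th:p} give independent Brownian motions $B'$ and $B''$, the first with covariance $\bar\tau\Sigma$, such that
\[
S_{T_k}\approx B'_k,\qquad T_k-k\bar\tau\approx B''_k .
\]
By Theorem A we can construct, from $B''$ and an auxiliary variable, a copy $T'$ of $T$ with $T'_k-k\bar\tau\approx B''_k$. Then $T'_k\approx T_k$, and $T'$ is independent of $B'$.

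Let $N(t)=\min\{k:T_k=t\}$ in discrete time and $N(t)=\max\{k:T_k\le t\}$ in continuous time. Define $N'$ likewise from $T'$. Almost surely, for large $k$, we have $T_{k+i}-T_k\ge i\bar\tau/2$ for all $i\ge C\log k$, and $\tau_k\le C\log k$. The same holds for $T'$, and it follows that $N(t)\approx N'(t)$. For large $k$ we also have $|B'_{k+i}-B'_k|\le C(i+\log k)$ for all $i\ge0$. Therefore
\[
S_t\approx S_{T_{N(t)}}\approx B'_{N(t)}\approx B'_{N'(t)} .
\]
The first relation is an equality in discrete time. In continuous time it holds because the identically distributed variables $\int_{T_k}^{T_{k+1}}|g(\xi_s)|\,\dd s$ have an exponential moment in case (a) and a $p$th moment in case (b).

At integer times, $B'_{N'(t)}$ is a random walk whose independent steps have covariance $\Sigma$ and an exponential moment. Another application of Theorem A proves the almost sure statements.

For bounded $g$, fix $n\ge2$ and $x\ge0$ and repeat the construction up to the index $C(n+x)$, using \eqref{KMT1} for each of the three couplings. By Chernoff bounds, outside an event of probability $e^{-x}$ both $N(n)$ and $N'(n)$ are below this index, and all the estimates above hold with $\log k$ replaced by $\log n+x$. This gives \eqref{prok}, and Lemma \ref{lem:iso} gives \eqref{KMT1}.

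Passing from integer to real times adds only the oscillations of $S$ and $B$ over unit intervals, which affect none of the conclusions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:rev}]
It remains to show that (ii) implies (i). Put
\[
\mathcal E(h)=\langle h,(I-Q)h\rangle=\tfrac12\E\big(h(\xi_1)-h(\xi_0)\big)^2 .
\]
Let $\pi(A)>0$. Inequality \eqref{KMT1} for $g=\pi(A)-1_A$ gives $\PP(\xi_1,\dots,\xi_n\notin A)\le Ce^{-cn}$. The self-adjoint operator $Q_A=1_{A^c}Q1_{A^c}$ thus satisfies
\[
\|Q_A^nh\|_2^2\le\|h\|_\infty^2\langle1,Q_A^{2n}1\rangle\le C\|h\|_\infty^2e^{-2cn}.
\]
By the spectral theorem and the density of bounded functions, $\|Q_A\|\le e^{-c}$. Hence
\begin{equation}\label{dir}
\mathcal E(h)\ge c_A\|h\|_2^2\quad\text{whenever }h\text{ vanishes on }A,
\end{equation}
with $c_A>0$. In particular the chain is ergodic.

Call $s$ \emph{admissible} if there are $h_k\ge0$ with $\|h_k\|_2=1$, $\mathcal E(h_k)\to0$ and $\limsup_k\pi(h_k>0)\le s$. The admissible numbers form a closed set. It does not contain $0$, for otherwise a subsequence would vanish on a common set of positive measure, contrary to \eqref{dir}.

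If \eqref{V} fails, there are functions of variance one and arbitrarily small energy. Subtracting a median and keeping the positive or negative part shows that $1/2$ is admissible. To reach a contradiction it suffices to show that $s^2$ is admissible whenever $s$ is.

Given $(h_k)$ for $s$, put $v_k=\min((h_k-\frac12)_+,1)$ and $f_k=\min(2h_k,1)$. Then $1_{v_k>0}\le f_k\le1_{h_k>0}$. We have $\|v_k\|_2\ge c>0$ for large $k$. Otherwise $\pi(h_k>\frac34)\to0$ along a subsequence, and the functions $(h_k-\frac34)_+$, whose norms are at least $\frac14$, would make $0$ admissible.

By ergodicity, every weak limit point of a bounded sequence whose energy tends to zero is constant. Apply this to $f_j$ and $v_j^2$. For fixed large $k$ we get
\[
\limsup_j\pi(v_kv_j>0)\le s\,\pi(v_k>0),\qquad\liminf_j\|v_kv_j\|_2\ge c^2 .
\]
Since $\mathcal E(v_kv_j)\le2\mathcal E(v_k)+2\mathcal E(v_j)$, the number $s^2$ is admissible.
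\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In each case we verify (S).

(a) On an absorbing set of full measure there is $V\ge1$, with $\pi(V)<\infty$, such that $Q^n$ converges geometrically for the norm $\sup|h|/V$ \cite[Chapters 15 and 16]{MT}. Multiplication by a bounded function is a bounded operator for this norm, so $Q_z$ is analytic.

(b) Take $\xi_k=(X_i)_{i\le k}$. Let $\B$ be the image of $\LL^\infty(\sigma(X_1,X_2,\dots))$ under $F\mapsto\E(F\mid\xi_0)$, with the quotient norm. Then $Q_z$ is induced by $F(X_1,X_2,\dots)\mapsto e^{z\cdot X_1}F(X_2,X_3,\dots)$, and $Q^mh=\pi(h)$.

(c) By Markov partitions, and up to a bounded coboundary, we may work on a one-sided subshift. Let $Q$ be the normalized transfer operator, which has a spectral gap on a Banach algebra of H\"older functions \cite{Bow,HH}. In the associated chain $\xi_{k-1}$ is the shift of $\xi_k$, so Birkhoff sums are backward sums.

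(d) Let $\xi_k$ be the direction of $A_k\cdots A_1v$, and let $X_k$ be the centered increment of the logarithm of its norm. Condition (S), on a space of H\"older functions on projective space, is Le Page's theorem \cite[Chapter V]{BL}.
\end{proof}

\appendix

\section{Technical lemmas}

\subsection{Standard results}\label{app:std}

\emph{Chain rule.} If $\mu$ is the law generated by successive kernels $\mu_j$, then coupling one coordinate at a time gives, for any random elements $V_1,\dots,V_k$,
\begin{equation}\label{chainrule}
\tv\big(\law(V_1,\dots,V_k),\mu\big)\le\sum_{j\le k}\E\,\tv\big(\law(V_j\mid V_1,\dots,V_{j-1}),\,\mu_j(V_1,\dots,V_{j-1};\cdot)\big).
\end{equation}

\emph{Goldstein's theorem} \cite{Gol}. Let $(V_j)$ and $(V'_j)$ be random sequences with values in Polish spaces. If the total variation distance between the laws of $(V_j)_{j\ge i}$ and $(V'_j)_{j\ge i}$ tends to $0$ as $i\to\infty$, the sequences can be coupled so that almost surely $V_j=V'_j$ for all large $j$.

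\emph{Shao's inequality} \cite{Shao}. Let $(X_k)$ be stationary and centered, with maximal correlation coefficients $\rho(n)\le\kappa^{n-1}$ for some $\kappa<1$. Then for $s\ge2$,
\begin{equation}\label{ros}
\E\max_{k\le n}|S_k|^s\le C(s,\kappa,d)\big(n^{s/2}\|X_1\|_2^s+n\|X_1\|_s^s\big).
\end{equation}
The hypothesis holds for Markov additive processes such that $Q$ has norm $\kappa$ on $\LL^2_0(\pi)$.

\subsection{Two coupling lemmas}

\begin{lemma}\label{lem:ou}
Let $U:\R^d\to\R$ be smooth, with bounded first and second derivatives. Suppose that $|\nabla U|\le H$, where $H$ is $\frac12$-Lipschitz. Then a vector $\zeta$ with density proportional to $e^{-|x|^2/2+U(x)}$ can be coupled with a stationary Ornstein--Uhlenbeck process $G$, of covariance $e^{-|t-s|}I$, so that
\[
|\zeta-G(0)|\le\int_0^\infty e^{-t/2}H(G(-t))\,\dd t .
\]
\end{lemma}

\begin{proof}
The given density is invariant for $\dd\zeta(t)=(-\zeta(t)+\nabla U(\zeta(t)))\,\dd t+\sqrt2\,\dd B_t$. Take a stationary solution on $\R$ and put $G(t)=\sqrt2\int_{-\infty}^te^{s-t}\,\dd B_s$. Then
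\[
D(t):=\zeta(t)-G(t)=\int_{-\infty}^te^{s-t}\nabla U(\zeta(s))\,\dd s
\]
is bounded and satisfies $D'=-D+\nabla U(G+D)$. Hence $|D|'\le-\frac12|D|+H(G)$ almost everywhere. Integrate this inequality from $-\infty$ to $0$.
\end{proof}

\begin{lemma}\label{lem:iso}
Let $B$ be a Brownian motion with a fixed covariance. If for all $n\ge2$ and $x\ge0$ there is a coupling satisfying \eqref{prok}, then for each $n\ge2$ there is a coupling satisfying \eqref{KMT1}.
\end{lemma}

\begin{proof}
Let $\mu$ and $\nu$ be the laws of $(S_k)_{k\le n}$ and $(B_k)_{k\le n}$. Write $A^s$ for the closed $s$-neighbourhood of a closed set $A$ in the norm $\|y\|=\max_k|y_k|$. By \eqref{prok},
\[
\nu(A^{C(\log n+x)})\ge\mu(A)-e^{-x}.
\]
The measure $\nu$ is the image of a standard Gaussian measure under a linear map of norm at most $C\sqrt n$. With $\Phi$ the normal distribution function, the Gaussian isoperimetric inequality \cite{Bor} gives
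\[
\Phi^{-1}(\nu(A^1))\ge\Phi^{-1}(\nu(A))+c/\sqrt n .
\]
Let $u\in(0,1)$ and $\bar u=\min(u,1-u)$. On $[u-\bar u/2,u]$ the derivative of $\Phi^{-1}$ is at most $C/\bar u$. So if $e^{-x}$ is a small multiple of $\bar u/\sqrt n$, one further unit of enlargement recovers the lost mass $e^{-x}$. That is,
\[
\mu(A)\ge u\quad\Longrightarrow\quad\nu(A^{s(u)})\ge u,\qquad\text{where }s(u)=C_3\log(n/\bar u).
\]

Put $\lambda=1/(2C_3)$. By Kantorovich duality \cite[Theorem 5.10]{Vil}, the minimum of $\E e^{\lambda\|S-B\|}$ over all couplings is the supremum of $\mu(f)-\nu(h)$ over bounded continuous $f,h$ with $f(y)-h(y')\le e^{\lambda\|y-y'\|}$.

For such a pair let $f^*(u)=\sup\{t:\mu(f\ge t)\ge u\}$, and define $h^*$ likewise under $\nu$. The implication above, applied to $A=\{f\ge f^*(u)\}$, gives $h^*(u)\ge f^*(u)-e^{\lambda s(u)}$. Therefore
\[
\mu(f)-\nu(h)=\int_0^1(f^*-h^*)\,\dd u\le\int_0^1\sqrt{n/\bar u}\,\dd u\le3\sqrt n .\qedhere
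\]
\end{proof}

\end{document}
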